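# Semistable reduction of affine varieties on finite étale covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K=k((\pi))$, with $k$ algebraically closed of characteristic $p>0$. We prove that every smooth affine $K$-variety has, after a finite extension of $K$, a finite étale cover which is the interior of a projective strictly semistable pair. The pair can be chosen to dominate any given model, so de Jong's semistable alteration can be made finite étale over any smooth affine open subset of the generic fibre. There is no restriction on $p$ or on the dimension. As applications, we obtain smooth alterations over perfect fields that are finite étale over a prescribed smooth affine open subset, and semistable finite étale covers of smooth affinoids.

## Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, let $R=k[[\pi]]$ have fraction field $K$, and let $U$ be a smooth quasi-projective $K$-variety. A *semistable compactification* of $U$ is a regular projective $R$-scheme $Y$ containing $U$ as a dense open subscheme, such that the special fibre is reduced and $Y\setminus U$ is a strict normal crossings divisor. The semistable reduction problem reads as follows.

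**Question.** *Does $U$ have a semistable compactification after a finite extension of $K$?*

The answer is yes for curves [DM], and for the analogous question in residue characteristic $0$ [KKMS]. In characteristic $p$ the problem is open. Resolving the singularities of a model is not known to suffice, because components of multiplicity divisible by $p$ create new singularities after base change.

**Example.** Let $f\in k[y_1,\dots,y_n]$, with $n\geq2$, vanish at the origin and have an isolated critical point there. Near the origin, the hypersurface $\pi=s^p(1+f)$ is regular and its special fibre has smooth support. Adjoining $\pi^{1/p}$ and normalizing gives $w^p=f$, which can be very singular.

De Jong [dJ, Theorem 6.5] showed that the answer becomes yes if $U$ is replaced by an alteration. This alteration may ramify over $U$ and may have fibres of positive dimension there. Gabber [ILO, Exposé X] and Temkin [Tem] controlled its degree. Less is known about its étale locus. Over a perfect field, Bhatt and Snowden [BS, Theorem 1.1] found smooth alterations that are finite étale near a given finite set of smooth points. Hartl [Har] found semistable étale coverings of smooth quasi-compact rigid spaces, which need not be finite. We are thus led to a second question.

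**Question.** *Can the alteration be chosen finite étale over all of $U$?*

If $U$ is geometrically simply connected, this is the first question again. We answer it for every affine $U$.

**Theorem A** (Theorem 4.1). *Let $U$ be a smooth affine $K$-variety and $X$ a proper $R$-scheme containing $U$ as a dense open subscheme. There are a finite extension $K'/K$, a finite étale cover $U'\to U_{K'}$, and a semistable compactification $Y$ of $U'$ over the integers of $K'$, such that $U'\to U$ extends to a morphism $Y\to X$.*

Passing to the generic fibre extends the theorem of Bhatt and Snowden from finite sets to affine open sets.

**Theorem B** (Theorem 5.1). *Let $X$ be an integral proper scheme over a perfect field of characteristic $p$, and $U\subseteq X$ a nonempty smooth affine open subset. There is an alteration $Y\to X$, finite étale over $U$, such that $Y$ is smooth and projective and the preimage of $X\setminus U$ is the support of a strict normal crossings divisor.*

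Passing to formal completions makes Hartl's coverings finite, for affinoids over $K$.

**Theorem C** (Theorem 5.2). *After a finite extension of $K$, every smooth $K$-affinoid space has a finite étale covering with a strictly semistable formal model.*

Resolution of singularities has recently been announced in positive characteristic. Perry and Schreieder [PS] sketch a proof for $p$ large relative to the dimension, and their Remark 2 reports an anonymous Lean proof for all $p$. We have not examined these proofs and do not use them. A resolution that preserves the smooth locus and produces a normal crossings boundary would imply Theorem B. We know of no way to deduce Theorems A and C from any form of resolution.

The proof first treats varieties with global étale coordinates, by de Jong's induction. A general $U$ carries a vector bundle whose total space has such coordinates. The main difficulty is to cut back down to the dimension of $U$, keeping both étaleness over $U$ and log smoothness at the boundary. We do this with a triangular system of equations, after making the coordinates close to $p$-th powers along the boundary.

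Several ingredients have precedents. Adding $p$-th powers to change a map at infinity is Kedlaya's device [Ked]. Achinger [Ach] used nonlinear projections to control ramification at infinity, and reduced questions on affine schemes to schemes with étale coordinates. Kresch and Vistoli [KV] obtained finite covers by passing to a bundle and cutting. The replacement of $p$-th roots by approximate ones, with no inseparability in the interior, appears in dimension one in [Bas, §2]. The critical points in §1.4 are those studied by Kollár [Kol, V.5].

### Organization of the paper

- Section 1 recalls log smooth pairs and proves three auxiliary results, on extending morphisms, on finite étale multisections, and on one isolated singularity.
- Section 2 treats varieties with étale coordinates.
- Section 3 proves a Bertini theorem that cuts out finite étale covers with semistable compactifications.
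- Section 4 constructs a scheme to which this Bertini theorem applies, and proves Theorem A.
- Section 5 deduces Theorems B and C.

## Notation and conventions

Varieties are separated, of finite type and geometrically integral. A *cover* is a finite étale surjective morphism of varieties. A *model* of a $K$-variety $U$ is an integral projective $R$-scheme containing $U$ as a dense open subscheme. A *special point* of an $R$-scheme is a closed point of its special fibre.

To *enlarge $K$* is to replace it by a finite extension, possibly inseparable, and to base change everything, normalizing the schemes that were normal. Constructions made over $\overline K$ are defined over $K$ after enlarging it.

Differentials are relative to the ground field or to $R$. *Étale coordinates* on a smooth variety are global functions whose differentials form a basis of the cotangent bundle. For a matrix $A$, we write $A^{(p)}$ for the matrix of $p$-th powers of its entries. The total space of a vector bundle $E$ is $\operatorname{Tot}(E)$. If a Cartier divisor $\Psi$ has local equation $\psi$, a section of $\mathcal O(\Psi)$ is a rational function $f$ with $\psi f$ regular. A *flag* on $\mathcal O^m$ is a chain of surjections $\mathcal O^m=E_m\to\dots\to E_0=0$, with $E_i$ locally free of rank $i$.

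## 1. Preliminaries and auxiliary results

### 1.1. Log smooth pairs

Let $\sigma\subseteq\mathbb R^d$ be a rational polyhedron with integral vertices that contains no line. Let $\mathbf T_\sigma$ be the spectrum of the $R$-algebra spanned by the Laurent monomials $\pi^au^b$ such that $a+\langle b,\cdot\rangle\geq0$ on $\sigma$. This scheme is normal, has reduced special fibre, and contains the torus $\mathbb G_{m,K}^d$. Enlarging $K$ dilates $\sigma$, so rational vertices can always be made integral.

Let $W$ be a normal flat $R$-scheme of finite type, with a dense open subset $W^\circ\subseteq W_K$. We call $W^\circ$ the *interior* and its complement in $W$ the *boundary*.

**Definition 1.1.** A *chart* at a special point $x$ is a system $(u_1,\dots,u_d)$ defining an étale morphism from an étale neighbourhood of $x$ to some $\mathbf T_\sigma$, under which the interior is the preimage of the torus. The pair $(W,W^\circ)$ is *log smooth* if every special point has a chart. *Log coordinates* at $x$ are rational functions on $W$, invertible on the interior near $x$, whose logarithmic differentials form a basis of $\Omega_W(\log)$ at $x$.

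If $W$ is proper, the charts cover $W$. A semistable compactification has charts on Zariski neighbourhoods.

The torus orbits divide the special fibre of a log smooth pair into finitely many smooth *strata*. The stratum $T$ through $x$ corresponds to a face of $\sigma$, of dimension $c(x)=d-\dim T$. Let $M_x$ be the group of étale germs at $x$ of functions invertible on the interior, modulo units and $K^\times$. It is the lattice of integral linear forms on that face, and has rank $c(x)$. A Cartier divisor supported on the boundary gives an affine function on $\sigma$, which we denote by the same letter.

We use three standard facts; see [Kat].

- **(L1)** Suppose that $u_1,\dots,u_c$ lift a basis of $M_x$, and that regular functions $y_1,\dots,y_{d-c}$ restrict to local parameters of $T$. Then $(u,y)$ is étale at $x$ over some $\mathbf T_{\sigma'}\times\mathbb A^{d-c}$. In particular, a hypersurface transverse to the strata is log smooth.
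- **(L2)** For $f$ regular, the value of $df$ in $\Omega_W(\log)\otimes k(x)$ depends only on the differential of $f|_T$ at $x$.
- **(L3)** Multiplying the members of a chart by elements of $1+\mathfrak m_x^2$ gives a chart. The same holds for log coordinates.

**Theorem 1.2.** *Let $(W,W^\circ)$ be log smooth, with $W$ projective and connected. After enlarging $K$, there is a projective toroidal modification $Y\to W$ such that $Y$ is a semistable compactification of $W^\circ$. It is log étale, it has a relatively ample divisor supported on the boundary, and it is an isomorphism over the toroidal strata of $W_K$ of codimension at most one.*

*Proof.* By [Niz, §5], a projective subdivision makes $W$ regular with strict normal crossings boundary. Each cone is then the product of a vertical and a horizontal regular cone. After a ramified base change, [KKMS, III, Theorem 4.1] gives a projective unimodular subdivision of the vertical part with reduced special fibre. Take its joins with the horizontal cones. The last assertion holds because a ray cannot be subdivided. ∎

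### 1.2. Extending morphisms to models

**Lemma 1.3.** *Let $V$ be a smooth affine $K$-variety with a morphism to a projective $R$-scheme $M$. After enlarging $K$, there is a cover $V_1\to V$ with the following property. If $Y$ is a regular model of a cover $V'$ of $V_1$, over any finite extension of $K$, then $V'\to M$ extends to $Y$.*

*Proof.* Embed $V$ as a closed subscheme of an affine space over $R$ and take its projective closure. By [RG, I, 5.7.12], a blow-up $X$ of this closure with centre outside $V$ maps to $M$. A large multiple of the hyperplane at infinity, minus the exceptional divisor, is ample and effective with support $X\setminus V$. So we may embed $X\subseteq\mathbb P^r_R$ with $V=X\cap\{T_0\neq0\}$.

Fix $\ell\geq3$ prime to $p$, and define $X_1\to X$ by the homogeneous equations
$$(y_{ij}^\ell-T_i^\ell-T_j^\ell)^p=y_{ij}T_0^{p\ell-1}\qquad(1\leq i<j\leq r).$$
This morphism is finite, and it is étale over $V$. On $T_0=0$ the equations become those of Fermat curves of positive genus. Along a rational curve in this locus all ratios $T_i/T_j$ would therefore be constant, contradicting finiteness. So this locus contains no rational curve over any algebraically closed field.

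Let $V_1$ be a geometric component of the preimage of $V$. Given $Y$, consider the closure of the graph of $V'\to X_1$ in $Y\times X_1$. Since $V'\to V$ is proper, its fibres over $Y$ are points or lie in $\{T_0=0\}$. A proper scheme over a regular integral base, with no rational curves in its geometric fibres, has the property that every rational section extends (Abhyankar; see [GLL, Proposition 6.2]). Thus $Y$ maps to $X_1$, and hence to $M$. ∎

### 1.3. Finite étale multisections

In this subsection $U$ is a smooth affine variety of dimension $n$ over an algebraically closed field of characteristic $p$.

**Proposition 1.4.** *Let $S\to U$ be smooth and affine. Suppose that it has a section over a finite flat surjective local complete intersection $T\to U$. Suppose also that the class of the cotangent complex of $T/U$ in $K_0(T)$ is an integral combination of line bundles. Then $S$ has a section over a cover of $U$.*

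*Proof.* We first make the cotangent class zero. Let $\Pi\subseteq\operatorname{Pic}T$ be generated by the line bundles that occur, and let $I\subseteq K_0(T)$ be the subgroup generated by the classes $[\mathcal L]-1$ with $\mathcal L\in\Pi$. Then $I$ is a nilpotent ring, finitely generated as a group, and it contains the cotangent class. Frobenius pullback $\mathrm{Fr}^*$ acts on $I^j/I^{j+1}$ by $p^j$. Hence $(1-\mathrm{Fr}^*)I\supseteq cI$ for some $c\geq1$.

For a vector bundle $\mathcal E$ and a line bundle $\mathcal L$ on $T$, the algebras
$$\operatorname{Sym}(\mathcal E)/(\mathrm{Fr}^*\mathcal E)\qquad\text{and}\qquad\operatorname{Sym}(\mathcal L)/(\mathcal L^d)$$
are finite faithfully flat local complete intersections. Their cotangent classes are the pullbacks of $(1-\mathrm{Fr}^*)[\mathcal E]$ and $[\mathcal L]-[\mathcal L^d]$, and fibre products add these classes. The monoid of classes obtained in this way contains $cI$, because every class on the affine scheme $T$ is a vector bundle minus a trivial one.

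Since $I/cI$ is finite, each $\mathcal L\in\Pi$ satisfies $[\mathcal L^d]-1\in cI$ for some $d\geq1$. So the monoid contains $[\mathcal L]-1$, and therefore all of $I$. Replacing $T$ by one of these fibre products, we may assume that its cotangent class is zero.

Embed $T$ in $\mathbb A^M_U$, with coordinates $t_1,\dots,t_M$. Its conormal module is stably free, hence free after increasing $M$. Lift a basis to functions $G_1,\dots,G_M$. By smoothness, $T\to S$ extends to an affine étale neighbourhood $\Omega$ of $T$ in $\mathbb A^M_U$ [Stacks, Tag 07M7]. Shrink $\Omega$ so that the $G_i$ cut out $T$, and keep one connected component that meets $T$.

Choose an integral compactification $\overline\Omega$, projective over $U$, such that $(G_1:\dots:G_M)$ is a morphism on $\overline\Omega\setminus T$. Let $\mathcal J$ be the ideal of $\overline\Omega\setminus\Omega$. Gluing $\mathcal O_\Omega$ to the pullback of $\mathcal O(1)$ gives a line bundle $\mathcal M$ on $\overline\Omega$. The $G_i$ are sections of $\mathcal M$ with common zero locus $T$.

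Let $\widehat\Omega$ be the blow-up of $T$, with exceptional divisor $E$. It is projective over $\mathbb P^{M-1}_U$, and $\mathcal O(1)=\mathcal M(-E)$. Let $\alpha_j\in H^1(\widehat\Omega,\mathcal J(j))$ be the coboundary of $1$ in
$$0\to\mathcal J(j)\to\mathcal J\mathcal M^j\to\mathcal O_{jE}\to0 .$$
The module $\bigoplus_{j\geq1}H^1(\widehat\Omega,\mathcal J(j))$ is finitely generated over the homogeneous coordinate ring of $\mathbb P_U^{M-1}$. So for some $a$ we have $\alpha_a=\sum_{j<a}c_j\alpha_j$, where $c_j$ is a form of degree $a-j$. Thus $1-\sum c_j(G)$ lifts to a section $J$ of $\mathcal J\mathcal M^a$. As $\Omega$ is normal, $J$ descends to $\overline\Omega$. It vanishes outside $\Omega$ and at no point of $T$.

For a large multiple $q$ of $p$, each $J^{q-1}t_i$ is regular on $\overline\Omega$. The sections $J^q$ and $G_i^{aq}-J^qt_i$ then have no common zero, and define a proper morphism $\overline\Omega\to\mathbb P^M_U$. The preimage of $\mathbb A^M_U$ is $\{J\neq0\}\subseteq\Omega$. There the morphism is given by $(G_i^a/J)^q-t_i$, so it is étale, hence finite étale and surjective. A component of the preimage of the zero section is the required cover. ∎

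**Corollary 1.5.** *After replacing $U$ by a cover, there are an integer $N\geq n$ and a flag $E_\bullet$ on $\mathcal O_U^N$ such that $\operatorname{Tot}(E_{N-n})$ has étale coordinates.*

*Proof.* Every vector bundle on $U$ splits into line bundles on a cover. Indeed, general hypersurfaces of large degree cut out a complete intersection $T$ in its flag bundle that is finite and surjective over $U$ [KV, Lemma 3.1]. It is flat over $U$, and its cotangent class is a combination of line bundles. The tautological flag splits on the affine scheme $T$. So Proposition 1.4 applies to the scheme of decompositions into line bundles.

We may thus assume that $\Omega_U$ splits. Choose a closed embedding $\iota:U\to\mathbb A^N$. Let $S\to U$ parametrize the idempotent $N\times N$ matrices $e$ of rank $n$ for which $\ker e^{(p)}$ is complementary to $d\iota(T_U)$. This scheme is smooth and affine, being the nonvanishing locus of a determinant.

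Taking $p$-th roots of the entries of a projector onto $d\iota(T_U)$ gives a section over $U^{1/p}$. The cotangent class of $U^{1/p}/U$ is $[\Omega_{U^{1/p}}]-[\Omega_U]$. By Proposition 1.4, we may therefore assume that $S$ has a section $e$ over $U$.

The bundle $\ker e^{(p)}$ has local bases whose entries are $p$-th powers. Hence the map $\operatorname{Tot}(\ker e^{(p)})\to\mathbb A^N$ given by $(u,\nu)\mapsto\iota(u)+\nu$ is everywhere étale. Put $E_{N-n}=\mathcal O^N/\operatorname{im}e^{(p)}\cong\ker e^{(p)}$. Splitting the kernel and image of $e^{(p)}$ on a further cover completes this quotient to a flag. ∎

### 1.4. An isolated singularity

Call a critical point of $f\in k[[y_1,\dots,y_n]]$ *ordinary* if the quotient by the partial derivatives has length $1$, or has length $2$ when $p=2$ and $n$ is odd. Among critical germs, this is a nonempty open condition on the $3$-jet [Kol, V.5].

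**Lemma 1.6.** *Let $\Phi$ be a function on a smooth $R$-scheme of relative dimension $n+1$, with no critical point on the generic fibre. Let $x$ be a special point of $Z=\{\Phi=0\}$. Suppose that $\Phi\equiv\gamma^p-f(y_1,\dots,y_n)$ modulo $\pi$ in formal coordinates at $x$, where $f$ has an ordinary critical point. After enlarging $K$, some normalized blow-up of $Z$ with centre supported at $x$ is log smooth above $x$, the boundary being the special fibre.*

*Proof.* **Normal form.** By the splitting lemma, a change of coordinates gives $\Phi\equiv Q(y)-w^d$ modulo $\pi$, in one of two cases:

1. $d=p$ and $Q$ is a nondegenerate quadratic form;
2. $p=2$, $d=3$ and $Q=Q'(y_1,\dots,y_{n-1})+y_n^2$, with $Q'$ nondegenerate.

The Tjurina algebra has basis $1,w,\dots,w^{p-1}$ in the first case, and $1,w,y_n,wy_n$ in the second. By versality, after a formal change of coordinates over $R$, the function $\Phi$ is a unit times a polynomial $F$. In case 1, $F=Q(y)-P(w)$ with $P$ monic of degree $p$. In case 2, $F$ is $Q'$ plus a Weierstrass cubic in $(w,y_n)$. Since $Z_K$ is smooth, $P$ has distinct roots and the cubic is smooth over $K$.

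**Rescaling.** After enlarging $K$ and changing coordinates, there is a nonzero $\delta\in\pi R$ such that
$$F_1(y,w)=\delta^{-2d}F(\delta^dy,\delta^2w)$$
has coefficients in $R$, and every singular point of $\{\overline F_1=0\}$ is an isolated critical point of the reduction $\overline F_1$. In case 1, move one root of $P$ to $0$ and take $\delta^2$ to be a root of least valuation. The rescaled polynomial has degree $p$ and at least two distinct roots modulo $\pi$, so its reduction has nonzero derivative. In case 2, pass to a minimal Weierstrass equation with smooth or nodal reduction [Sil, VII.1.3 and VII.5.4].

The restricted power series $\delta^{-2d}\Phi(\delta^dy,\delta^2w)$ reduces to a constant multiple of $\overline F_1$. By Krull's theorem, an isolated zero of its $n+1$ partial derivatives modulo $\pi$ lifts to the generic fibre. This is excluded by hypothesis, so $\{\overline F_1=0\}$ is smooth.

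After translating $w$ by $a\delta^2$ for a general $a\in k$, the hypersurface $\{\overline F_1(y,0)=0\}$ is smooth too. In case 1 it is a nonzero level set of $Q$. In case 2 the coefficient of $y_n$ is nonzero, since a smooth Weierstrass cubic in characteristic $2$ has a term $y_n$ or $wy_n$.

**Blowing up.** By Artin approximation [Art, Corollary 2.6], $(Z,x)$ and $(\{F=0\},0)$ have a common étale neighbourhood. So we may assume that $Z=\{F=0\}\subseteq\mathbb A_R^{n+1}$. Take the normalized blow-up of the ambient space along
$$(y_1^2,\dots,y_n^2,w^d,\delta^{2d})\cdot(y_1,\dots,y_n,w,\delta^d).$$
At a point where $w^d$ is the only listed generator that generates the first ideal, $F/w^d$ is a unit. Measure valuations in units of the valuation of $\delta$. Up to permuting the $y_i$, the strict transform is then covered by four open sets:

- $\mathbf T_{[0,d]}\times\mathbb A^n$, with coordinates $y_1$ and $(y_i/y_1,\ w/y_1)$;
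- $\mathbf T_\triangle\times\mathbb A^{n-1}$, with coordinates $(w,y_1)$ and $(y_i/y_1)$, where $\triangle$ is the convex hull of $(0,0)$, $(2,d)$ and $(d,d)$;
- $\mathbf T_{[2,d]}\times\mathbb A^n$, with coordinates $w$ and $(y_i/\delta^d)$;
- $\mathbb A^{n+1}$, with coordinates $(y_i/\delta^d,\ w/\delta^d)$.

Each is log smooth, with the special fibre as boundary. On each stratum, the equation $F/y_1^2$ or $F/\delta^{2d}$ restricts to an initial form of $F$, up to a monomial. Let $\alpha$ be the valuation of $w$ and $\beta$ the least valuation of the $y_i$.

If $\beta<d$, the initial form is $Q(y)-w^d$ when $d\alpha=2\beta$, and $Q(y)$ otherwise. Both define smooth hypersurfaces where $y\neq0$. If $\beta\geq d$, it is $\overline F_1(y,w)$ when $\alpha=2$, and $\overline F_1(y,0)$ otherwise. These also define smooth hypersurfaces. So the strict transform is transverse to all strata, and (L1) applies. ∎

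## 2. Compactifying varieties with étale coordinates

This section proves the following case of Theorem A. Properties (i) and (ii) will be needed in Section 4.

**Theorem 2.1.** *Let $V$ be a smooth affine $K$-variety with étale coordinates $z=(z_1,\dots,z_N)$. After enlarging $K$, there are a cover $V'\to V$, a semistable compactification $Y$ of $V'$, and a matrix $A\in\mathrm{GL}_N(\mathcal O(V'))$ such that:*

*(i) some ample divisor on $Y$ is supported on the boundary;*

*(ii) with $w=A^{(p)}z$, every special point of $Y$ has log coordinates $u_1,\dots,u_N$ satisfying $u_i\in K(V')^p\cdot K(w_1,\dots,w_i)$.*

We first fibre all of $V$ in smooth pointed curves.

**Lemma 2.2.** *Work over $\overline K$ and suppose that $N\geq2$. There are $a,g_1,\dots,g_{N-1}\in\mathcal O(V)$ such that the functions*
$$f_i=z_{i+1}+a^pz_i+g_i^p$$
*identify $V$ with the complement of at least three disjoint sections in a smooth projective family of connected curves over $\mathbb A^{N-1}$.*

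*Proof.* Embed $V$ in an affine space, with the $z_i$ among the coordinates. Let $\overline V$ be its projective closure, let $s=0$ be the hyperplane at infinity, and write $z_i=Z_i/s$. Fix a linear form $\ell$ that vanishes on no component of $\overline V\setminus V$.

For $d\geq2$, general forms $\gamma_1,\dots,\gamma_{N-1}$ of degree $d+1$ cut $\overline V\setminus V$ in a finite set $\Sigma$. This set has at least three points and misses $\{\ell=0\}$. Put $a=(\ell/s)^d$ and $g_i=\gamma_i/s^{d+1}$. Then $f_1,\dots,f_{N-1},z_1$ are étale coordinates, so $f$ is smooth.

Let $c_i$ be the coordinates on $\mathbb A^{N-1}$. Clearing denominators in $f_i=c_i$ gives the equations
$$\varphi_i+s^{pd+p-1}(Z_{i+1}-c_is)=0,\qquad\varphi_i=\gamma_i^p+\ell^{pd}s^{p-1}Z_i. \tag{2.1}$$
They define a subscheme $\mathcal C_0\subseteq\overline V\times\mathbb A^{N-1}$ with underlying set $V\sqcup(\Sigma\times\mathbb A^{N-1})$. Every component has dimension at least $N$, so $V$ is dense in it.

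We show that $\mathcal C_0$ is formally a constant family along $s=0$. Set $\ell=1$, and let $\Lambda=\overline K[T]/(P)$ be the ring of this affine part of $\overline V$. Let $\widehat\Lambda$ be the $s$-adic completion of $\Lambda[c]$. Over $\widehat\Lambda$, consider the equations in $T$ which say that $P(T)=0$ and that $\varphi_i(T)$ equals the left side of (2.1). The tautological point solves them modulo $s^{pd}$.

We apply Elkik's form of Newton's lemma [Elk, Lemme 1]. It concerns a complete noetherian ring without $s$-torsion. If the Jacobian ideal at a solution modulo $s^j$ contains $s^h$, and $j>2h$, there is an exact solution congruent to it modulo $s^{j-h}$. Here the Jacobian ideal is the sum, over all subsystems, of the maximal minors of the subsystem times its conductor ideal in the whole system.

The differentials $d\varphi_i=s^p\,dz_i$ are independent on $V$, and the partial derivatives of the $\varphi_i$ depend on neither $d$ nor the $\gamma_i$. So $h$ can be fixed before $d$. For large $d$ we obtain a $\overline K[c]$-endomorphism of $\widehat\Lambda$ that sends $\varphi_i$ to the left side of (2.1). It is congruent to the identity modulo $s^2$, so it is an automorphism.

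The completion of $\mathcal C_0$ along $s=0$ is therefore that of $C\times\mathbb A^{N-1}$, where $C$ is the curve $\{\varphi=0\}$. Reduction and normalization commute with completion, by excellence. Hence the normalization of $(\mathcal C_0)_{\mathrm{red}}$ is smooth over $\mathbb A^{N-1}$, and the complement of $V$ in it consists of at least three disjoint sections. Its Stein factorization is a connected étale cover with a section, so its fibres are connected. ∎

*Proof of Theorem 2.1.* We use induction on $N$. The case $N=0$ is trivial. If $V$ is geometrically $\mathbb A^1$ or $\mathbb G_m$, take $Y=\mathbb P^1_R$. For any other curve, the stable reduction theorem gives a stable pointed curve over $\overline B=\operatorname{Spec}R$, and the last three paragraphs below apply.

Let $N\geq2$, and take the fibration of Lemma 2.2. By [dJ, 2.24], level structures give a projective scheme $\overline M$, finite over the stack of stable pointed curves and étale over the locus of smooth curves. So the classifying map lifts to $\overline M$ on a cover of $\mathbb A^{N-1}$. Apply Lemma 1.3 to this cover, and then the induction hypothesis. We obtain a cover $B'\to\mathbb A^{N-1}$, a semistable compactification $\overline B$ of $B'$ mapping to $\overline M$, and a matrix $A_B$.

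The variety $V'=V\times_{\mathbb A^{N-1}}B'$ is now the interior of a stable pointed curve $\mathcal C\to\overline B$ that is smooth over $B'$. At a node, $\mathcal C$ is étale locally given by $xy=\text{monomial}$. So it is log smooth over $\overline B$, with reduced special fibre. Let $Y\to\mathcal C$ be given by Theorem 1.2.

The relative log canonical bundle of $\mathcal C$ is relatively ample, and $dz_1$ trivializes it on $V'$. Together with (i) for $\overline B$ and Theorem 1.2, this gives (i).

We have $(f_1-g_1^p,\dots,f_{N-1}-g_{N-1}^p,z_1)=A_1^{(p)}z$ for an invertible matrix $A_1$. Put $A=\operatorname{diag}(A_B,1)A_1$. For $i<N$, the function $w_i$ differs from $(A_B^{(p)}f)_i$ by a $p$-th power. Since $Y\to\overline B$ is log smooth, log coordinates from $\overline B$ can be completed to log coordinates on $Y$ by one more function $u_N$. The condition on $u_N$ is empty, because $w$ is a system of étale coordinates. This proves (ii). ∎

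## 3. Cutting out finite étale covers

Let $U$ be a smooth affine $K$-variety of dimension $n\geq1$, let $X$ be a model of $U$, and let $E_\bullet$ be a flag on $\mathcal O_X^m$. Let $(W,W^\circ)$ be a connected log smooth pair with function field $L$. Suppose given morphisms $W\to B\to X$, where $B$ is projective, $W\to B$ is affine, and $W^\circ$ is the preimage of $U$. Finally, let
$$\tau:W^\circ\to U\times\mathbb A^m$$
be an étale $U$-morphism. Write $L_i\subseteq L$ for the compositum of $L^p$ and the function field of $\operatorname{Tot}(E_i)$, embedded by $\tau$. Thus $L_m=L$.

**Theorem 3.1.** *Assume the following.*

*(a) The functions on $B$ pull back into $L_0$. Every special point of $W$ has log coordinates $u_1,\dots,u_{n+m}$ with $u_1,\dots,u_{n+i}\in L_i$ for all $i$.*

*(b) There is an effective ample Cartier divisor $\Psi$ on $B$ whose preimage is the boundary of $W$. Its local equation $\psi$ has nonzero class in $M_x$ whenever $c(x)>0$.*

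*(c) There are sections $\Gamma_1,\dots,\Gamma_m$ of $\mathcal O_W(\Psi)$ that define a finite morphism $W\to\operatorname{Tot}(\mathcal O_B(\Psi)^m)$.*

*Then, after enlarging $K$, some cover of $U$ has a semistable compactification mapping to $X$.*

We begin by adding one variable $v$. Choose a power $q_0$ of $p$ such that the class of $\psi$ in $M_x$ is not divisible by $q_0$ whenever $c(x)>0$. Let $W'$ be the normalization of $\operatorname{Spec}_W\mathcal O_W[\psi v^{q_0}]$ in $L(v)$. Over $U$ it equals $W^\circ\times\mathbb A^1$. With $\Gamma_{m+1}=v^{q_0}$, it is finite over $\operatorname{Tot}(\mathcal O_B(\Psi)^{m+1})$.

After enlarging $K$, the pair $(W',W^\circ\times\mathbb G_m)$ is log smooth. Its charts have polyhedra
$$\{(s,\nu)\in\sigma\times\mathbb R:\ \Psi(s)+q_0\nu\geq0\}.$$
Moreover,
$$v\notin pM_x\quad\text{at every special point }x\text{ of }W'\text{ with }c(x)>0. \tag{3.1}$$
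This is clear for a face containing the direction of the $\nu$-axis. Any other face is a graph over a face of $\sigma$. That face has an integral direction $s$ along which $\Psi$ has slope $p^ja$, with $p\nmid a$ and $p^j<q_0$. Then $(q_0p^{-j}s,-a)$ is an integral direction of the graph along which $\nu$ has slope prime to $p$.

Next we write down the equations. Put $\mathcal A_i=\mathcal O_{W'}\cap L_i(v)$, regarded as a quasi-coherent $\mathcal O_B$-algebra. It contains $\mathcal O_{W'}^p$, so it is finitely generated by the Artin–Tate lemma. Choose a coherent submodule that contains $1$ and generates $\mathcal A_i$, and let $\mathcal C_i$ be the span of the products of three of its sections. Let $\mathcal N_i=\ker(\mathcal O^m\to E_i)$.

For a large multiple $q$ of $p$, take
$$g_i\in H^0(B,\mathcal N_{i-1}\otimes\mathcal C_{i-1}(q\Psi))\quad(1\leq i\leq m),\qquad g_{m+1}\in H^0(B,\mathcal C_m(q\Psi)).$$
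Set
$$G=(\Gamma_1^q,\dots,\Gamma_m^q)+g_1+\dots+g_m,\qquad G'=\Gamma_{m+1}^q+g_{m+1}.$$
For $q$ large, $\psi^q\tau$ and $\psi^{pq}v$ are regular and vanish on the special fibre. Define $Z\subseteq W'$ by
$$\psi^q(G-\tau)=0,\qquad\psi^{pq}\big((G')^p-v\big)=0. \tag{3.2}$$

**Lemma 3.2.** *For $q$ large and any choice of the $g_i$, the scheme $Z$ is finite over $B$. Its part $Z^\circ$ over $U$ is finite étale and surjective over $U$. The locus $G=\tau$ in $W^\circ\times\mathbb A^1$ is étale over $U\times\mathbb A^1$.*

*Proof.* Identify the tangent bundle of $W^\circ\times\mathbb A^1$ relative to $U\times\mathbb A^1$ with $\mathcal O^m$, using $\tau$. The differential of $g_i$ kills $\mathcal N_{i-1}$ and takes values in $\mathcal N_{i-1}$. So $dG$ maps each $\mathcal N_j$ into $\mathcal N_{j+1}$, and $d(G-\tau)$ is invertible. This proves the last assertion, and shows that
$$\Theta=(G-\tau,\ (G')^p-v):W^\circ\times\mathbb A^1\to U\times\mathbb A^{m+1}$$
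is étale.

Consider the equations $\Theta=\lambda$ on $W'\times\mathbb A^{m+1}$, with denominators cleared as in (3.2). Locally on $B$ they say that $(\psi\Gamma_i)^q$, or $(\psi\Gamma_{m+1})^{pq}$, equals a section of $\mathcal C[\lambda]$. Here $\mathcal C\subseteq\mathcal O_{W'}$ is a coherent $\mathcal O_B$-module independent of $q$.

Choose generators $e_j$ of $\mathcal O_{W'}$ as a module over $\mathcal O_B[\psi\Gamma]$. The elements of $\mathcal Ce_j$ are combinations of these generators with coefficients of degree at most some $d$. If $q>d$, the equations lower the degree of every $(\psi\Gamma)^\alpha e_j$ with some $\alpha_i\geq pq$. So they define a scheme finite over $B\times\mathbb A^{m+1}$.

Setting $\lambda=0$ shows that $Z$ is finite over $B$. Restricting to $U$ shows that $\Theta$ is proper, hence finite étale and surjective. ∎

Choose a local basis $e_1,\dots,e_m$ of $\mathcal O_X^m$ with $\mathcal N_i=\langle e_{i+1},\dots,e_m\rangle$. Let $\gamma_1,\dots,\gamma_m$ be the coordinates of $\psi^q(G-\tau)$ in this basis, and put $\gamma_{m+1}=\psi^qG'$. Along a stratum with $c=0$, let $v_0$ be a multiple of $v$ by a constant in $K^\times$ such that $v_0$ is a unit.

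**Lemma 3.3.** *For $q$ large and $g_1,\dots,g_{m+1}$ general modulo $\pi$, every stratum $T$ of $W'$ has the following properties.*

*(i) The functions $\gamma_i|_T$ have independent differentials at their common zeros.*

*(ii) If $c=0$, the restriction of $v_0$ to their common zero locus has only ordinary critical points.*

*Proof.* Fix a closed point $x\in T$, and let $\mathcal J_i$ be the image of $\mathcal A_{i-1,x}$ in $\mathcal O_{T,x}/\mathfrak m_x^4$. The $3$-jet of $\gamma_i$ lies in $\mathcal J_i$ and depends only on $g_1,\dots,g_i$. The module $\mathcal C_{i-1}$ surjects onto $\mathcal J_i$. Since $\Psi$ is ample, for $q$ large the sheaves from which the $g_i$ are taken have their $3$-jets generated by global sections at all closed points of $B$. So the affine map from the space of parameters modulo $\pi$ to $\prod\mathcal J_i$ is surjective.

We have $\dim T=n+m+1-c$, and vanishing at $x$ imposes $m+1$ conditions. It therefore suffices to show that, among jets vanishing at $x$, those violating (i) or (ii) have codimension at least $n+1-c$. The incidence set then cannot dominate the space of parameters.

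For (i), the field $L_{i-1}(v)$ contains the $n+i$ log coordinates $v,u_1,\dots,u_{n+i-1}$. Consider the monomials in these whose class lies in $pM_x$. Their exponents form a subspace of $\mathbb F_p^{n+i}$ of codimension at most $c$. The same bound holds with $M_x$ replaced by the subgroup of classes of rational functions, and we use that subgroup. Dividing such a monomial by a constant and a $p$-th power gives a unit of $\mathcal A_{i-1}$ with the same logarithmic differential.

By (L2), the linear parts of $\mathcal J_i$ thus span a space of dimension at least $n+i-c$. For the linear part of $\gamma_i$ to lie in the span of the preceding $i-1$ imposes at least $n+1-c$ conditions. This proves (i).

For (ii), rescale and translate the log coordinates to obtain local parameters $y_0=v_0-v_0(x),y_1,\dots,y_{n+m}$ of $T$. The space $\mathcal J_i$ contains all polynomials in $y_0,\dots,y_{n+i-1}$, and its linear parts are spanned by these variables. Let $\Sigma_i$ be the set of vanishing jets for which $d\gamma_1,\dots,d\gamma_{i-1}$ are independent modulo $dy_0$ but $d\gamma_1,\dots,d\gamma_i$ are not. It is irreducible of codimension $n$. When (i) holds, $x$ is a critical point exactly when the jet lies in some $\Sigma_i$.

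On $\Sigma_i$, it is an open condition that (i) holds and the critical point is ordinary. This condition is satisfied by
$$\gamma_j=y_j\ \ (j<i),\qquad\gamma_i=y_0-f(y_i,\dots,y_{n+i-1}),\qquad\gamma_j=y_{n+j-1}\ \ (j>i),$$
where $f$ vanishes at $0$ and has an ordinary critical point there. So it fails in codimension at least $n+1$. ∎

*Proof of Theorem 3.1.* Choose $Z$ as in Lemmas 3.2 and 3.3, and let $x$ be a special point of $Z$. All the $\gamma_i$ vanish at $x$, and near $x$ the equations are
$$\gamma_1=\dots=\gamma_m=0,\qquad\gamma_{m+1}^p=\psi^{pq}v.$$

Suppose first that $c=c(x)>0$. By (3.1), the class of $\psi^{pq}v$ in $M_x$ is $\ell$ times a primitive class, with $p\nmid\ell$. Extracting an $\ell$-th root of a unit étale locally, we can write $\psi^{pq}v=\pi^au_1^\ell$, where now $u_1,\dots,u_c$ lift a basis of $M_x$. By (L1) and Lemma 3.3(i), $Z$ is étale over
$$\{\gamma^p=\pi^au_1^\ell\}\times\mathbb A^{n-c}\ \subseteq\ \mathbf T_{\sigma'}\times\mathbb A^1\times\mathbb A^{n-c}.$$
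After enlarging $K$, the normalization of this binomial hypersurface is toric. It has the same polyhedron $\sigma'$, and its character lattice is enlarged by $u_1^{1/p}$. So the normalization of $Z$ is log smooth above $x$, with interior $Z^\circ\setminus\{v=0\}$.

Suppose now that $c(x)=0$. Then $Z'=\{\gamma_1=\dots=\gamma_m=0\}$ is smooth over $R$ at $x$, and $\gamma_{m+1}$ is part of a system of parameters. After enlarging $K$, write $v_0=\mu^pv$ with $\mu\in K^\times$, and put $\gamma=\mu G'$. Up to a unit, $\gamma$ is $\gamma_{m+1}$ divided by a positive power of $\pi$. So $\operatorname{Spec}\mathcal O_{Z'}[\gamma]$ is smooth over $R$, and its special fibre is $\{\gamma_{m+1}=0\}\times\mathbb A^1$.

In it, the hypersurface $\Phi=\gamma^p-v_0=0$ is finite over $Z$ and has the same generic fibre. By Lemma 3.3(ii), its special fibre is reduced, and is smooth away from finitely many points lying over ordinary critical points. Hence this hypersurface is the normalization of $Z$. By the last assertion of Lemma 3.2, $d\Phi=-dv_0$ has no zero on the generic fibre. So Lemma 1.6 applies at each singular point.

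After these finitely many blow-ups we have a projective log smooth pair over $X$, with interior $Z^\circ\setminus\{v=0\}$. Its part over $U$ is still $Z^\circ$. The charts above show that $Z^\circ$, like $W^\circ\times\mathbb A^1$, is a union of toroidal strata of codimension at most one in the generic fibre.

Apply Theorem 1.2 to a connected component. The resulting scheme $Y$ contains a component $U'$ of $Z^\circ$ unchanged. The set $Y\setminus U'$ is the support of the pullback of $\Psi$, so it is a union of components of a strict normal crossings divisor. Thus $Y$ is a semistable compactification of $U'$. ∎

## 4. Compactifying arbitrary smooth affine varieties

**Theorem 4.1.** *Let $U$ be a smooth affine $K$-variety and $X$ a proper $R$-scheme containing $U$ as a dense open subscheme. After enlarging $K$, there is a cover $U'\to U$ with a semistable compactification $Y$ such that $U'\to U$ extends to $Y\to X$.*

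We construct the data of Theorem 3.1. We may assume that $n=\dim U\geq1$ and, by [RG, I, 5.7.12], that $X$ is a model. We are free to replace $U$ by a cover, and $X$ by a model of that cover mapping to $X$.

### 4.1. A partial compactification

By Corollary 1.5, we may assume given a flag $E_\bullet$ on $\mathcal O_U^N$ with the following property. If $V_i=\operatorname{Tot}(E_i)$, then $V=V_{N-n}$ has étale coordinates $z_1,\dots,z_N$. Let $t=(t_1,\dots,t_N)$ be the fibre coordinates on $V_N=U\times\mathbb A^N$.

Let $f_1,\dots,f_r$ generate $\mathcal O(U)$ as an $R$-algebra, and put $f_0=1$. Replacing $X$ by the closure of a graph, we may assume that the flag extends to $X$ and that every fractional ideal $(f_0,\dots,f_j)$ is invertible. Write $(f_0,\dots,f_r)=\mathcal O(D)$. The divisor $D$ is nef and effective, with support $X\setminus U$.

By Lemma 1.3 and Theorem 2.1, there are $V'$, $Y$ and $A$ as in that theorem, with two further properties.

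1. The map $V'\to V$ extends to a morphism from $Y$ to the bundle of lines in $E_{N-n}\oplus\mathcal O_X$.
2. For $i\leq N-n$, the pullbacks of $\Omega_{V_i}$ extend to subbundles of $\bigoplus_l\mathcal O_Y\,dz_l$.

Starting from $Y_{N-n}=Y$, we define schemes $Y_i$ with line subbundles of $E_i\oplus\mathcal O$. Let $Y_{i+1}\to Y_i$ be the $\mathbb P^1$-bundle of lines in the preimage of that subbundle in $E_{i+1}\oplus\mathcal O$. Add to its boundary the section given by $\ker(E_{i+1}\to E_i)$. Then $Y_N$ is a semistable compactification of
$$V''=V'\times_VV_N,$$
and it has an ample divisor supported on the boundary. The functions $t$ define a morphism $Y_N\to\mathbb P^N_R$. Let $H$ be the pullback of the hyperplane at infinity. Since $V''\to V_N$ is finite, the nef divisor $H+D$ is supported on the whole boundary.

The scheme $Y^{1/p}$ is semistable over $R^{1/p}$, and so is $Y^*=Y_N\times_YY^{1/p}$. From now on replace $K$ by $K^{1/p}$. Put
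$$F=K(V''),\qquad\zeta_l=z_l^{1/p},\qquad\omega=A\zeta.$$
The function field of $Y^*$ is $F(\zeta)$, of degree $p^N$ over $F$.

Choose an effective ample divisor $\Psi$ on $Y^*$ supported on the whole boundary. Such divisors span a nonempty open cone. We may therefore assume that the linear part of $\Psi$ is nonzero on every face of positive dimension, and is not a multiple of that of $H$ on any face of dimension at least two.

Choose $b$ such that $bH>\Psi$ along every boundary component not contained in $D$. Then add a multiple of the special fibre to $\Psi$, so that $\Psi>bH$ along every vertical component. This preserves the earlier conditions.

Let $\psi$ and $\chi$ be local equations of $\Psi$ and $H$. Define $S$ as the normalization of $\operatorname{Spec}_{Y^*}\mathcal O[\psi/\chi^b]$.

**Lemma 4.2.** *After enlarging $K$, the following hold.*

*(i) The scheme $S$ is log smooth, with the same interior and the same chart functions as $Y^*$. Its boundary is the support of $D$, and also the support of $\Psi$.*

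*(ii) The functions $t_l^b$ define a finite morphism $S\to\operatorname{Tot}(\mathcal O_{Y^*}(\Psi)^N)$.*

*(iii) The function $\Psi$ is nonconstant on every face of $S$ of positive dimension.*

*Proof.* A chart of $Y^*$ with polyhedron $\sigma$ gives a chart of $S$ with polyhedron $\sigma\cap\{\Psi\geq bH\}$. At a boundary point of $Y^*$ outside $D$, the function $\chi^b/\psi$ is regular and vanishes. No point of $S$ lies above such a point, which proves (i).

The functions $\psi t_l^b=(\psi/\chi^b)(\chi t_l)^b$ are regular on $S$. Since $\chi$ and the $\chi t_l$ generate the unit ideal, $\psi/\chi^b$ is a linear combination of $\psi$ and the $\psi t_l^b$. This proves (ii).

For (iii), only the faces contained in $\{\Psi=bH\}$ remain to be checked. If such a face has positive dimension, it is a hyperplane section of a face $\sigma$ of $Y^*$ of dimension at least two. We have $\Psi>bH$ at the vertices of $\sigma$, and $\Psi$ increases along its unbounded directions. So $H$ is nonconstant on $\sigma$. The linear parts of $\Psi$ and $H$ are then independent, and $\Psi$ is nonconstant on the section. ∎

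### 4.2. Approximate $p$-th roots

The interior of $S$ is inseparable over $V''$. We now exchange $\zeta$ for new variables which are free in the interior and approximate $\zeta$ at the boundary.

Let $P=\operatorname{Tot}(\mathcal O_S(p\Psi)^{N(r+1)})$. Group its tautological rational functions into vectors $\eta_0,\dots,\eta_r$ of length $N$, so that the entries of the $\psi^p\eta_j$ are fibre coordinates. For a large integer $e$, to be fixed below, put
$$h_j=f_j^e,\qquad s_j=h_j\zeta+\eta_j,\qquad L=F(s_0,\dots,s_r).$$
The function field of $P$ is $L(\zeta)$, which is purely inseparable of degree $p^N$ over $L$. Define $W$ to have the same underlying space as $P$, with
$$\mathcal O_W=\mathcal O_P\cap L.$$
It is normal and of finite type, and $P\to W$ is finite. Its part over $U$ is $W^\circ=V''\times\mathbb A^{N(r+1)}$, with fibre coordinates $s_j$.

Put $m=N+N(r+1)$ and
$$\tau=(t,\ s_1-h_1s_0,\ \dots,\ s_r-h_rs_0,\ As_0):W^\circ\to U\times\mathbb A^m.$$
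This map is étale. Extend $E_\bullet$ to a flag on $\mathcal O_X^m$ by letting $E_i$, for $i\geq N$, be the projection to the first $i$ coordinates. This defines the fields $L_i$ of Section 3.

**Proposition 4.3.** *For $e$ large, $(W,W^\circ)$ is log smooth, and pullback to $P$ identifies the groups $M_x$. Every special point of $W$ has log coordinates whose first $n+i$ members lie in $L_i$, for all $i$.*

*Proof.* **Local data.** Cover the special fibre of $S$ by finitely many open sets $S_0$, each lying over an affine open $Y_0\subseteq Y^{1/p}$. We can do so in such a way that each carries the following data, independent of $e$.

- A local equation $\psi$ of $\Psi$, and an index $j$ such that $1/f_j$ is a local equation of $D$.
- A chart $y_1,\dots,y_N$ on $Y_0$.
- Log coordinates $u_1,\dots,u_N$ on $Y_0$ with $u_i\in K(V')(\omega_1,\dots,\omega_i)$. These are the $p$-th roots of those in Theorem 2.1(ii).
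- Fibre coordinates $\phi_1,\dots,\phi_n$ of the successive $\mathbb P^1$-bundles, with $\phi_i\in K(V')K(V_{N-n+i})$, such that $(y,\phi)$ is a chart on $S_0$.
- A matrix $C\in\mathrm{GL}_N(\mathcal O(Y_0))$ whose first $n+i$ rows span the pullback of $\Omega_{V_i^{1/p}}$ on the interior, in the basis $d\zeta$, for $0\leq i\leq N-n$. It exists by property 2 in §4.1.

Above $S_0$, put
$$\varepsilon=(h_j\psi^p)^{-1}\in F,\qquad\xi=\psi^p\eta_j,\qquad\widetilde\zeta=s_j/h_j=\zeta+\varepsilon\xi.$$
The entries of $\widetilde\zeta$ lie in $L$, and so do the $\xi_l^p$.

Write $O(\varepsilon)$ for a polynomial in $\varepsilon$ and $\xi$ that is divisible by $\varepsilon$, and whose coefficients are regular on the interior of $S_0$ and independent of $e$. The function $\varepsilon$ is a local equation of $eD-p\Psi$, and $D$ is supported on the whole boundary. So, for $e$ large, any finite collection of such expressions lies in $\mathfrak m_x^2$ at every special point $x$ of $P$ above $S_0$. Only finitely many occur below, and we fix $e$ accordingly.

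The functions $\omega$ are étale coordinates on the interior $Y_0^\circ$. Hence every $a\in\mathcal O(Y_0^\circ)$ is uniquely a sum $\sum a_\alpha\omega^\alpha$, with $0\leq\alpha_l<p$ and $a_\alpha\in\mathcal O(Y_0^\circ)\cap K(V')$. Define
$$\widetilde a=\sum a_\alpha(A\widetilde\zeta)^\alpha\in L.$$
Expanding gives
$$\widetilde a=a+\varepsilon\Big(\sum_l\frac{\partial a}{\partial\zeta_l}\,\xi_l+O(\varepsilon)\Big). \tag{4.1}$$
In particular, $\widetilde a/a=1+O(\varepsilon)$ when $a$ is invertible on $Y_0^\circ$.

Fix a special point $x$ above $S_0$. Each ideal $(h_0,\dots,h_i)$ is invertible. So the linear forms $T_1-h_1T_0,\dots,T_i-h_iT_0$ generically span a subbundle of the dual of $\mathcal O_X^{r+1}$. Near the image of $x$, choose forms $\lambda_1,\dots,\lambda_r$ whose first $i$ members are a basis of this subbundle for every $i$. Together with $T_j$ they form a basis of the dual.

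Put $\xi_i'=\psi^p\lambda_i(\eta_0,\dots,\eta_r)$. Then the entries of $\xi$ and of the $\xi_i'$ are fibre coordinates on $P$. Moreover, $\xi_i'$ is an $F$-linear combination of the vectors
$$\eta_a-h_a\eta_0=s_a-h_as_0\qquad(1\leq a\leq i). \tag{4.2}$$

**A chart on $W$.** By (4.1) and (L3), the functions $(\widetilde y,\phi,\xi',\xi)$ define an étale morphism from a neighbourhood $P_0$ of $x$ to $\mathbf T_\sigma\times\mathbb A^{Nr}\times\mathbb A^N$. Here $\sigma$ is the polyhedron of $S_0$.

Raising the last $N$ coordinates to the power $p$ is a universal homeomorphism of the target. By topological invariance of the étale site, $P_0$ is the pullback along this map of a scheme $W_0$ that is étale over the target, with coordinates $(\widetilde y,\phi,\xi',\xi^p)$.

These coordinates lie in $L$, and $K(W_0)$ is separable over the field they generate. As $K(P)/L$ is purely inseparable, we get $K(W_0)\subseteq L$. Both fields have index $p^N$ in $K(P)$, so they are equal. By normality, $W_0$ is open in $W$. This proves log smoothness and the assertion about $M_x$. It also shows that the kernel of
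$$\Omega_W(\log)\otimes k(x)\longrightarrow\Omega_P(\log)\otimes k(x) \tag{4.3}$$
has basis $d(\xi_1^p),\dots,d(\xi_N^p)$.

**The first $N$ log coordinates.** For $1\leq a\leq N$, let $i=\max(a-n,0)$. By the choice of $C$ we can write
$$\sum_lC_{al}\,d\zeta_l=\sum_\nu c_\nu\,db_\nu,$$
with $c_\nu,b_\nu\in\mathcal O(Y_0^\circ)$ and $b_\nu^p\in K(V_i)$. Define
$$\theta_a=\varepsilon^{-p}\sum_\nu\widetilde c_\nu^{\,p}\big(\widetilde b_\nu^{\,p}-b_\nu^p\big)\in L_i.$$
By (4.1), $\theta_a=\big(\sum_lC_{al}\xi_l+O(\varepsilon)\big)^p$, so $\theta_a$ is regular at $x$.

In $\Omega_{L/K}$ we have $d(b_\nu^p)=\sum_l(\partial b_\nu/\partial\zeta_l)^p\,dz_l$. We also have $dz_l=-\varepsilon^p\,d(\xi_l^p)$, because $z_l=\widetilde\zeta_l^{\,p}-\varepsilon^p\xi_l^p$. Therefore
$$d\theta_a=\sum_l\big(C_{al}+O(\varepsilon)\big)^p\,d(\xi_l^p).$$
Since $C$ is invertible, the $d\theta_a$ form a basis of the kernel of (4.3).

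**Conclusion.** Consider, in this order, the $n+m$ functions
$$\theta_1,\dots,\theta_N;\qquad\phi_1,\dots,\phi_n;\qquad\text{the entries of }\xi_1',\dots,\xi_r';\qquad\widetilde u_1,\dots,\widetilde u_N.$$
Add constants to the first and third groups to make their members units at $x$. The logarithmic differentials of the first group span the kernel of (4.3). Those of the other groups have independent images under (4.3), by (L3). So these functions are log coordinates on $W$.

It remains to see that the first $n+i$ lie in $L_i$. For the $\theta_a$ this was shown above. Since $V'\to V$ is étale, $L_{N-n}$ contains $K(V')$. This settles the second group and shows that $F\subseteq L_N$. The third group is then settled by (4.2).

Finally, $\widetilde u_i$ lies in the field generated over $F$ by the first $i$ entries of $A\widetilde\zeta$. We have $A\widetilde\zeta=As_0+h_j^{-1}A(s_j-h_js_0)$, so $\widetilde u_i\in L_{m-N+i}$, as required. ∎

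*Proof of Theorem 4.1.* Let $B$ have the same underlying space as $Y^*$, with
$$\mathcal O_B=\mathcal O_{Y^*}\cap\big(F(\zeta)^{p^2}\cdot K(U)\big).$$
It is finite over the second Frobenius twist of $Y^*$, hence projective, and it maps to $X$. Its function field lies in $L_0$, so $P\to B$ factors through an affine morphism $W\to B$. Together with Proposition 4.3, this gives hypothesis (a) of Theorem 3.1.

The local equations $\psi^{p^2}$ define an effective ample divisor $\Psi_B$ on $B$. It satisfies (b), by Lemma 4.2(i), Lemma 4.2(iii) and Proposition 4.3.

The $m$ functions $t_l^{bp^2}$ and $\eta_{jl}^p$ lie in $L$ and are sections of $\mathcal O_W(\Psi_B)$. By Lemma 4.2(ii), they make $P$, and hence $W$, finite over $\operatorname{Tot}(\mathcal O_B(\Psi_B)^m)$. This is (c), and Theorem 3.1 applies. ∎

**Remark 4.4.** Inseparable extensions of $K$ cannot be avoided. For $U=\mathbb A^1\setminus\{x^p=\pi\}$, every cover has a point at infinity whose residue field contains $\pi^{1/p}$. On a semistable compactification of a curve, the points at infinity are rational.

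## 5. Consequences for alterations and affinoids

**Theorem 5.1.** *Let $X$ be an integral proper scheme over a perfect field $k_0$ of characteristic $p$, and $U\subseteq X$ a nonempty smooth affine open subset. There is an alteration $Y\to X$, finite étale over $U$, such that $Y$ is smooth and projective and the preimage of $X\setminus U$ is the support of a strict normal crossings divisor.*

*Proof.* Let $k=\overline{k_0}$. Choose a component $U_0$ of $U_k$, with closure $X_0$ in $X_k$, and apply Theorem 4.1 to $(U_0)_K\subseteq(X_0)_R$. The generic fibre of the result is a smooth projective scheme over a finite extension $K'$ of $K$. It maps to $X_0$, and it carries a relative strict normal crossings divisor whose complement is finite étale over $(U_0)_{K'}$.

These data spread out, with the same properties, over a finitely generated $k$-subalgebra of $K'$. Specialize at a $k$-point, and descend to a finite extension of $k_0$. This extension is étale over $k_0$. Take for $Y$ a connected component of the result. The complement of the divisor is dense in $Y$ and proper over $U$, so it is the whole preimage of $U$. ∎

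**Theorem 5.2.** *After enlarging $K$, every smooth $K$-affinoid space has a finite étale surjective covering with a strictly semistable formal model.*

*Proof.* By Elkik's algebraization theorem [Elk, Théorème 7], the affinoid is the generic fibre of the $\pi$-adic completion of a flat affine $R$-scheme $X_0$ of finite type with smooth generic fibre. After enlarging $K$, the connected components of $(X_0)_K$ are varieties. Apply Theorem 4.1 to the closure of each component in a projective compactification $X$ of $X_0$. Let $Y\to X$ be the disjoint union of the results, which by Theorem 1.2 we may take over a common extension of $K$.

The scheme $Y\times_XX_0$ is strictly semistable and proper over $X_0$, and it is finite étale and surjective over $(X_0)_K$. By properness, the generic fibre of its completion is the full preimage of the affinoid. This is the required covering. ∎
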